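\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tnorm}[1]{\lVert #1\rVert_{\T}}
\newcommand{\fhat}[1]{\widehat{#1}}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}
\newcommand{\dimP}{\dim_{\mathrm P}}
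\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\raggedbottom

\title[Uniqueness along subsequences]
{Cantor uniqueness along subsequences and periodic blockers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study nonzero trigonometric series whose partial sums of orders $n_1<n_2<\cdots$ tend
to zero at every point. We prove that such a series with coefficients tending to zero
exists whenever $n_{k+1}\ge n_k^2$, and that none exists if $n_{k+1}\le n_k^\lambda$ for
some $\lambda<2$. The support of such a series has upper box and packing dimension at
least $2/3$, and this value is attained. These results answer two questions of Kozma and
Olevski\u{\i}. Both constructions proceed by cutting the support with randomly translated
periodic blockers. When the coefficients are unrestricted, we show that a series exists
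as soon as
\[
\sum_k\Bigl(1-\frac{n_k}{n_{k+1}}\Bigr)^2=\infty.
\]
This includes $n_k=2^k$ and disproves a conjecture of Bary from 1960.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

We write $\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and $\tnorm{x}=\dist(x,\Z)$. The partial sums of
a trigonometric series $T=\sum_{l\in\Z}\fhat T(l)e(lx)$ are
\[
S_nT(x)=\sum_{\abs l\le n}\fhat T(l)e(lx).
\]

\begin{definition}\label{def:null}
Let $(n_k)$ be an increasing sequence of positive integers. A trigonometric series $T$ is
\emph{null along $(n_k)$} if its coefficients are not all zero and
\[
\lim_{k\to\infty}S_{n_k}T(x)=0
\qquad\text{for every }x\in\T.
\]
\end{definition}

No exceptional points are allowed in this definition. Cantor's uniqueness theorem
\cite{Cantor} says that no series is null along the sequence of all positive integers.
Kozlov \cite{Kozlov} discovered that the theorem can fail along a subsequence. Bary
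\cite{Bary} showed that the subsequence need only grow slightly faster than
exponentially, and she conjectured that this rate is optimal; see
\cite[Section~1.2]{KO}. We record the conjecture in the following form.

\begin{conjecture}[Bary]\label{conj:bary}
If the ratios $n_{k+1}/n_k$ are bounded, then no trigonometric series is null along
$(n_k)$.
\end{conjecture}

The only progress on the conjecture that we know of is a result announced in \cite{KO},
which gives uniqueness when $n_{k+1}-n_k=o(\log k)$.

The problem changes considerably when the coefficients are required to decay.

\begin{definition}\label{def:pseudo}
A \emph{pseudofunction} is a trigonometric series whose coefficients tend to zero. We
regard it as a distribution on $\T$, and $\supp T$ denotes its support in that sense.
\end{definition}

Talalyan \cite{Talalyan} asked whether a pseudofunction can be null along a subsequence,
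and Ul'yanov \cite{Ulyanov} conjectured that it cannot. Kozma and Olevski\u{\i}
\cite{KO} constructed such a pseudofunction. They also proved that every example is
subject to two restrictions. The sequence cannot satisfy $n_{k+1}=n_k^{1+o(1)}$, and the
upper box dimension of the support is at least
\[
\tfrac12(\sqrt{17}-3)=0.561\ldots.
\]
The support in their example has dimension $1$, and they announced that its sequence can
be made doubly exponential. In \cite[Section~1.2]{KO} they asked for which $\lambda$ there
is an example with $n_{k+1}=n_k^\lambda$. They also asked about the sharpness of the
dimension bound, and in particular for an example of dimension less than $1$.

Our first theorem determines the critical exponent.

\begin{theorem}\label{thm:main}
Let $(n_k)$ be an increasing sequence of positive integers.
\begin{enumerate}
\item If $n_{k+1}\ge n_k^2$ for all large $k$, then some pseudofunction is null along
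$(n_k)$.
\item If there is $\lambda<2$ such that $n_{k+1}\le n_k^\lambda$ for all large $k$, then
no pseudofunction is null along $(n_k)$.
\end{enumerate}
\end{theorem}

In particular, the first question has a complete answer, endpoint included.

\begin{corollary}\label{cor:lambda}
Let $\lambda>1$, and let $n_k=\lfloor\exp(\lambda^k)\rfloor$ for large $k$. Some
pseudofunction is null along $(n_k)$ if and only if $\lambda\ge2$.
\end{corollary}

The second theorem determines the critical dimension. We write $\dimB$ and $\dimP$ for
upper box and packing dimension; see Subsection~\ref{subsec:dimensions}.

\begin{theorem}\label{thm:dimension}
If a pseudofunction $T$ is null along some sequence, then
\[
\dimB(\supp T)\ge\dimP(\supp T)\ge\frac23.
\]
There is such a pseudofunction for which both dimensions equal $2/3$.
\end{theorem}

Finally, we return to series with unrestricted coefficients.

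\begin{theorem}\label{thm:gaps}
Let $(n_k)$ be an increasing sequence of positive integers such that
\begin{equation}\label{eq:long-gaps}
\sum_{k=1}^\infty\Bigl(1-\frac{n_k}{n_{k+1}}\Bigr)^2=\infty.
\end{equation}
Then there is a real sine series which is null along $(n_k)$.
\end{theorem}

Condition \eqref{eq:long-gaps} holds for $n_k=2^k$, so Conjecture~\ref{conj:bary} is
false. It also holds for sequences of subexponential growth, such as
$n_k=\lfloor\exp\sqrt k\rfloor$. We do not know whether \eqref{eq:long-gaps} is necessary.

Let us explain the proofs and their sources. Iosevich, Kulkarni, Mora Cu\'ellar, Rojas
Aravena, and Yavicoli \cite{IKMRY} attacked the Erd\H{o}s similarity problem with
\emph{periodic blockers}. These are the sets on which $\tnorm{qx}$ is small, used at a
rapidly increasing sequence of frequencies $q$. In the same paper they built thin
supports of measures with Fourier decay by sampling independently in each cylinder and
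applying Hoeffding's inequality. We combine these two devices. On each component of the
current support we place an independent random translate
\[
\{x:\tnorm{qx+\theta}\le w\}
\]
of a blocker, and we discard everything outside it. The part that remains is reweighted
by $h(qx+\theta)$, where $h$ has mean one and has a partial sum that is very small on the
support of $h$. Periodicity preserves the low frequencies, while independence keeps all
the new Fourier coefficients small. One choice of parameters in this step gives the
exponent $2$, and another gives the dimension $2/3$.

The use of such a function $h$, and its construction by interpolation, are due to Kozma
and Olevski\u{\i} \cite{KO}. We need a version with an essentially optimal bound, which
we obtain by shrinking the support. Our lower bounds also start from an idea in
\cite{KO}, namely to pair the series with one of its own partial sums. The new ingredient
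there is a bound for the total variation of the truncated partial sum.
Theorem~\ref{thm:gaps} is proved by a different method, a duality argument modeled on
Beurling's gap theorem \cite[Chapter~VII]{Koosis}.

Section~\ref{sec:energy} contains the localization and energy estimates.
Section~\ref{sec:blockers} carries out the blocker construction and proves
Theorem~\ref{thm:main}. Theorem~\ref{thm:gaps} is proved in Section~\ref{sec:gaps}, and
Theorem~\ref{thm:dimension} in Section~\ref{sec:size}. The letters $C$ and $c$ denote
positive constants, which are absolute unless the context shows otherwise. We put
$\norm f_A=\sum_l\lvert\fhat f(l)\rvert$.

\section{Localization and energy of null series}\label{sec:energy}

\subsection{The localization principle}

We use Rajchman's form of Riemann's localization principle; see
\cite[Theorem~IX.4.9]{Zygmund} and \cite[Section~2.1]{KO}.

\begin{lemma}[Localization]\label{lem:localization}
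Let $T$ be a pseudofunction and let $\psi\in C^\infty(\T)$. Then $\psi T$ is a
pseudofunction, and $S_n(\psi T)-\psi S_nT$ tends to zero uniformly. In particular,
$S_nT(x)\to0$ for every $x\notin\supp T$.
\end{lemma}

We call a pseudofunction $T$ that is null along $(n_k)$ \emph{normalized} if it is real,
$\lvert\fhat T(l)\rvert\le1$ for every $l$, and
\[
\abs{S_{n_k}T(x)}\le1
\qquad\text{for all }x\in\supp T\text{ and all }k.
\]
The following reduction is taken from \cite{KO}.

\begin{lemma}\label{lem:normalize}
Let $T$ be a pseudofunction that is null along $(n_k)$, and let $U$ be an open arc meeting
$K=\supp T$. Then there is a normalized pseudofunction, null along $(n_k)$, whose support
is contained in $K\cap U$.
\end{lemma}

\begin{proof}
The closed sets $\{x:\sup_k\abs{S_{n_k}T(x)}\le j\}$, $j\ge1$, cover $\T$. By Baire's
theorem there is an open arc $V\subseteq U$ meeting $K$ such that the sums $S_{n_k}T$ are
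uniformly bounded on $K\cap V$. Choose a smooth $\psi$ supported in $V$ with $\psi T\ne0$.
By Lemma~\ref{lem:localization}, $\psi T$ is null along $(n_k)$, and the sums
$S_{n_k}(\psi T)$ are uniformly bounded on its support. A small multiple of the real or
the imaginary part of $\psi T$ has the required properties.
\end{proof}

\subsection{Growth of the energy}

In this subsection $T$ is normalized and $K=\supp T$. Put
\[
E(s)=\sum_{\abs l\le s}\lvert\fhat T(l)\rvert^2.
\]
Then $E(s)\le3s$ for $s\ge1$. Moreover, $E(s)\to\infty$. Otherwise $S_{n_k}T$ would
converge to $T$ in $L^2$ and to zero pointwise, which would give $T=0$.

Fix a real function $\chi\in C_c^\infty((-3,3))$ such that $\chi(u)=u$ for $\abs u\le2$.

\begin{lemma}[Truncation]\label{lem:truncation}
Let $n=n_k$ and $P=S_nT$. Let $\psi\in C^\infty(\T)$ satisfy $0\le\psi\le1$ and $\psi=1$
near $K$, and put $G=\psi\,\chi(P)$. Then
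\begin{equation}\label{eq:pairing}
E(n)\le\sum_l\lvert\fhat T(l)\rvert\,\lvert\fhat G(l)\rvert,
\end{equation}
and, for every $s\ge1$,
\begin{equation}\label{eq:G-tail}
\sum_{s<\abs l\le2s}\lvert\fhat G(l)\rvert^2
\le C\min\left\{\frac{\norm{G'}_1}{s},\frac{\norm{G'}_2^2}{s^2}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\abs P\le1$ on $K$, the real functions $G$ and $P$ agree near $K$. Hence
$E(n)=\langle T,P\rangle=\langle T,G\rangle$, which gives \eqref{eq:pairing}. The second
bound in \eqref{eq:G-tail} follows from Parseval's identity. For the first, take
$t=1/(4s)$. Then $\abs{e(lt)-1}^2\ge2$ for $s<\abs l\le2s$, while
\[
\norm{G(\cdot+t)-G}_2^2\le2\norm G_\infty\,t\,\norm{G'}_1 .
\]
Another application of Parseval's identity finishes the proof.
\end{proof}

The next proposition says that each small partial sum forces the energy to be squared.

\begin{proposition}\label{prop:squaring}
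If $n=n_k$ and $E(n)\ge2$, then there is an integer $j\ge0$ such that
\[
E(2^jn)\ge c\,2^j\frac{E(n)^2}{\log^2E(n)}.
\]
\end{proposition}

\begin{proof}
Write $E=E(n)$, and apply Lemma~\ref{lem:truncation} with $\psi=1$. The polynomial $P$ is
not constant, since $\norm P_2>1$ and $\abs P\le1$ on $K$. It therefore takes each value
at most $2n$ times. This and Parseval's identity give
\[
\norm{G'}_1\le2n\norm{\chi'}_1,
\qquad
\norm{G'}_2\le C\norm{P'}_2\le Cn\sqrt E.
\]
Let $W=\sup_{j\ge0}2^{-j}E(2^jn)$, which is finite. Split the sum in \eqref{eq:pairing}
into the ranges $\abs l\le n$ and $2^jn<\abs l\le2^{j+1}n$. By the Cauchy--Schwarz
inequality and \eqref{eq:G-tail},
\[
E\le C\sqrt W+C\sum_{j\ge0}\sqrt{2^jW}\,\min\bigl\{2^{-j/2},2^{-j}\sqrt E\bigr\}
\le C\sqrt W\log E.
\]
Thus $W\ge cE^2/\log^2E$.
\end{proof}

\section{Periodic blockers and doubly exponential subsequences}\label{sec:blockers}

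Let $M,D\ge1$. A real function $f\in C^\infty(\T)$ has \emph{type $(M,D)$} if
\[
\norm{f^{(j)}}_\infty\le M(j!)^2D^j
\qquad\text{for every }j\ge0.
\]
If such a function is supported in an arc $I$, then
\begin{equation}\label{eq:gevrey}
\lvert\fhat f(l)\rvert\le3M\abs I\exp\bigl(-\sqrt{\abs l/D}\,\bigr).
\end{equation}
Indeed, integrating by parts $j=\lfloor\sqrt{\abs l/D}\rfloor$ times bounds the
coefficient by $M\abs I(2\pi)^{-j}$. We fix an even function $\phi\ge0$ on $\R$, supported
in $[-1,1]$, with
\[
\int_\R\phi=1,
\qquad
\norm{\phi^{(j)}}_\infty\le C^{j+1}(j!)^2 .
\]
A multiple of $\exp(-1/(1-x^2))\mathbf 1_{(-1,1)}(x)$ will do. Put
$\phi_r(x)=r^{-1}\phi(x/r)$.

We first construct the weight carried by a blocker. It is essential that the powers
$w^{2m}$ and $w^{-2m}$ in the next lemma cancel.

\begin{lemma}\label{lem:weight}
There is a constant $C_0\ge1$ with the following property. For every integer $m\ge0$ and
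every $0<w\le\frac14$, there is a function $h=h_{m,w}$ of type
\[
\bigl(C_0^{m+1}w^{-2m-1},\ C_0(m+1)/w\bigr),
\]
supported in $\{\tnorm x\le w\}$, such that $\fhat h(0)=1$ and
\[
\abs{S_mh(x)}\le(2\pi w)^{2m}
\qquad\text{whenever }\tnorm x\le w.
\]
\end{lemma}

\begin{proof}
Let $P$ be the multiple of $\sin^{2m}(\pi x)$ that has mean one. It is a trigonometric
polynomial of degree $m$ with $\lvert\fhat P(l)\rvert\le1$. The mean of $\sin^{2m}(\pi x)$
is at least $4^{-m}$, so $0\le P(x)\le(2\pi w)^{2m}$ for $\tnorm x\le w$. We shall arrange
that $S_mh=P$.

Put $r=w/(2m+2)$ and $x_i=2ri$ for $\abs i\le m$. For $\abs l\le m$ we have
$\fhat\phi(rl)\ge\cos(\pi w)\ge\frac12$. Define the real trigonometric polynomials
\[
Q(x)=\sum_{\abs l\le m}\frac{\fhat P(l)}{\fhat\phi(rl)}\,e(lx),
\qquad
L_i(x)=\prod_{j\ne i}\frac{\sin\pi(x-x_j)}{\sin\pi(x_i-x_j)},
\]
all of degree at most $m$, and set
\[
a_i=\int_\T QL_i,
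\qquad
h(x)=\sum_{\abs i\le m}a_i\,\phi_r(x-x_i).
\]
For $\abs l\le m$, Lagrange interpolation gives $e(-lx)=\sum_ie(-lx_i)L_i(x)$. Therefore
\[
\fhat h(l)=\fhat\phi(rl)\sum_ia_ie(-lx_i)=\fhat\phi(rl)\fhat Q(l)=\fhat P(l).
\]

Since $\abs{x_i-x_j}\le\frac12$ and $m!\ge((m+1)/3)^m$,
\[
\prod_{j\ne i}\abs{\sin\pi(x_i-x_j)}
\ge\Bigl(\frac{2w}{m+1}\Bigr)^{2m}(m+i)!\,(m-i)!
\ge\Bigl(\frac{2w}{3}\Bigr)^{2m}.
\]
Also $\norm Q_2\le2\sqrt{2m+1}$, so $\abs{a_i}\le C^{m+1}w^{-2m}$. The supports of the
bumps $\phi_r(\cdot-x_i)$ lie in $[-w,w]$ and have disjoint interiors. The assertion about
the type now follows from the derivative bounds for $\phi$.
\end{proof}

A \emph{stage of type $(M,D)$} is a pair $(f,\mathcal I)$, where $f$ has type $(M,D)$ and
$\mathcal I$ is a finite family of pairwise disjoint closed arcs whose union contains
$\supp f$. The following lemma passes from one stage to the next.

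\begin{lemma}[Random blocking]\label{lem:block}
Let $(f,\mathcal I)$ be a stage of type $(M,D)$. Let $m\ge0$ and $q\ge D$ be integers, and
let $0<w\le\frac14$. Put
\[
M'=C_0^{m+1}w^{-2m-1}M,
\qquad
D'=D+\frac{C_0(m+1)q}{w},
\qquad
\tau=C_1M'D'\exp\bigl(-\tfrac14\sqrt{q/D}\,\bigr),
\]
where $C_1$ is a sufficiently large absolute constant. There is a stage $(g,\mathcal J)$
of type $(M',D')$ with the following properties.
\begin{enumerate}
\item[(a)] Every arc of $\mathcal J$ has length at most $2w/q$ and lies in an arc of
$\mathcal I$. Each $I\in\mathcal I$ contains at most $q\abs I+2$ arcs of $\mathcal J$.
\item[(b)] $\sum_{\abs l\le q/2}\lvert\fhat g(l)-\fhat f(l)\rvert\le\tau$.
\item[(c)] $\norm{\fhat g-\fhat f}_\infty
\le\tau+CwM'\sqrt{\log D'}\,\bigl(\sum_{I\in\mathcal I}\abs I^2\bigr)^{1/2}$.
\item[(d)] If $(m+\frac14)q\le n\le(m+\frac34)q$, then $\abs{S_ng}\le M(2\pi w)^{2m}+\tau$
on every arc of $\mathcal J$.
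\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=h_{m,w}$, and denote the type in Lemma~\ref{lem:weight} by $(M_h,D_h)$. The
functions $f_I=f\mathbf 1_I$, $I\in\mathcal I$, are smooth and have type $(M,D)$. For
parameters $\theta_I\in\T$, to be chosen below, define
\[
g(x)=\sum_{I\in\mathcal I}f_I(x)\,h(qx+\theta_I).
\]
Let $\mathcal J$ consist of the components of the sets
$I\cap\{x:\tnorm{qx+\theta_I}\le w\}$. Then (a) holds, and Leibniz's rule shows that $g$
has type $(MM_h,D+qD_h)=(M',D')$.

Write $f_I=f_I^\flat+f_I^\sharp$, where $f_I^\flat$ is the part of the Fourier series with
frequencies $\abs\zeta<q/4$. Let $f=f^\flat+f^\sharp$ and $g=g^\flat+g^\sharp$ be the
resulting decompositions. By \eqref{eq:gevrey},
\[
\sum_I\norm{f_I^\sharp}_A\le CMD\exp\bigl(-\tfrac14\sqrt{q/D}\,\bigr),
\qquad
1\le\norm h_A\le CM_hD_h.
\]
Since $DD_h\le D'$, we may fix $C_1$ so that
\begin{equation}\label{eq:sharp-part}
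\norm h_A\sum_I\norm{f_I^\sharp}_A\le\frac\tau2.
\end{equation}
In particular, $\norm{f^\sharp}_A$ and $\norm{g^\sharp}_A$ are at most $\tau/2$. Now
\begin{equation}\label{eq:flat-part}
g^\flat(x)=\sum_{j\in\Z}\fhat h(j)\,e(jqx)\sum_Ie(j\theta_I)f_I^\flat(x).
\end{equation}
The $j$th term has spectrum in the interval $(jq-q/4,jq+q/4)$, and the term with $j=0$ is
$f^\flat$. This proves (b). For $n$ as in (d), it also shows that
\[
S_ng^\flat(x)=\sum_If_I^\flat(x)\,(S_mh)(qx+\theta_I).
\]
By \eqref{eq:sharp-part}, it follows that $S_ng$ differs by at most $\tau$ from
$\sum_If_I(x)(S_mh)(qx+\theta_I)$. On an arc of $\mathcal J$ at most one term of the last
sum is nonzero, and Lemma~\ref{lem:weight} bounds it by $M(2\pi w)^{2m}$. This proves (d).

For (c), take the $\theta_I$ independent and uniformly distributed, and put
$\sigma^2=M^2\sum_I\abs I^2$. For $j\ne0$ and $\abs\zeta<q/4$, the sum
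\[
X_{j,\zeta}=\sum_Ie(j\theta_I)\fhat{f_I}(\zeta)
\]
has independent terms of mean zero, and the term indexed by $I$ has modulus at most
$M\abs I$. Hoeffding's inequality \cite{Hoeffding} for the real and imaginary parts gives
\[
\mathbb P\bigl(\abs{X_{j,\zeta}}>t\sigma\bigr)\le4\exp(-t^2/4).
\]
With $t=4\sqrt{\log(2q\abs j)}$, these probabilities have sum less than $1$ over all $j$
and $\zeta$. We can therefore fix the $\theta_I$ so that
$\abs{X_{j,\zeta}}\le4\sigma\sqrt{\log(2q\abs j)}$ for every such pair. By
\eqref{eq:flat-part}, each nonzero coefficient of $g^\flat-f^\flat$ has the form
$\fhat h(j)X_{j,\zeta}$. Finally, \eqref{eq:gevrey} gives
\[
\lvert\fhat h(j)\rvert\sqrt{\log(2q\abs j)}
\le6wM_h\exp\bigl(-\sqrt{\abs j/D_h}\,\bigr)\sqrt{\log(2q\abs j)}
\le CwM_h\sqrt{\log D'},
\]
and (c) follows.
\end{proof}

We next pass to the limit. The parameters are left free, since the proposition will be
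used again in Section~\ref{sec:size}.

\begin{proposition}[Passage to the limit]\label{prop:limit}
Let $(f_k,\mathcal I_k)$, $k\ge k_0$, be stages of types $(M_k,D_k)$ with
$\fhat{f_{k_0}}(0)=1$. Suppose that for $k>k_0$ the $k$th stage is obtained from the
preceding one by Lemma~\ref{lem:block}, with parameters $m_k,q_k,w_k$ and error $\tau_k$.
Let $(n_k)$ be an increasing sequence of integers such that
\[
(m_k+\tfrac14)q_k\le n_k\le(m_k+\tfrac34)q_k,
\qquad
n_k\le q_j/2\quad\text{for all }j>k.
\]
Assume that
\[
\sum_{k>k_0}\tau_k<1,
\qquad
\sum_{k>k_0}\norm{\fhat{f_k}-\fhat{f_{k-1}}}_\infty<\infty,
\]
and that $M_{k-1}(2\pi w_k)^{2m_k}\to0$ as $k$ tends to infinity through an infinite set
$\mathcal K$. Then there is a pseudofunction which is null along $(n_k)_{k\in\mathcal K}$
and whose support lies in the union of $\mathcal I_k$ for every $k$.
\end{proposition}

\begin{proof}
The sequences $\fhat{f_k}$ converge uniformly on $\Z$, so their limit is the coefficient
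sequence of a pseudofunction $T$. By Lemma~\ref{lem:block}(b),
$\lvert\fhat T(0)-1\rvert<1$, and hence $T\ne0$. The unions of the families $\mathcal I_k$
are closed and decreasing, so each of them contains $\supp T$. If $x\in\supp T$, then
parts (b) and (d) of the same lemma give
\[
\abs{S_{n_k}T(x)}
\le\abs{S_{n_k}f_k(x)}+\sum_{j>k}\tau_j
\le M_{k-1}(2\pi w_k)^{2m_k}+\sum_{j\ge k}\tau_j,
\]
which tends to zero along $\mathcal K$. At all other points we apply
Lemma~\ref{lem:localization}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
We may delete finitely many terms of the sequence, and we may insert new ones. Inserting
$n_k^2$ whenever $n_{k+1}>n_k^4$, and repeating as necessary, we may assume that $n_1$ is
as large as we wish and that
\[
n_k^2\le n_{k+1}\le n_k^4
\qquad\text{for all }k\ge1.
\]
Put $L_k=\log n_k$. Let $A$ be a large absolute constant, and define
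\[
\alpha_2=\frac1{100},
\qquad
\alpha_{k+1}=\alpha_k+\frac{A}{\sqrt{L_k}} .
\]
Since $L_{k+1}\ge2L_k$, we have $\alpha_k\le1/50$ for all $k$ when $n_1$ is large. We
construct stages $(f_k,\mathcal I_k)$ of types $(M_k,D_k)$ such that
\begin{equation}\label{eq:induction}
M_k\le n_{k+1}^{\alpha_{k+1}},
\qquad
D_k\le n_k^{1.1},
\qquad
\abs I\le n_k^{-0.9}\quad\text{for all }I\in\mathcal I_k.
\end{equation}
To begin, let $f_1(x)=h_{0,1/4}(n_1x)$, and let $\mathcal I_1$ consist of the components
of $\{\tnorm{n_1x}\le\frac14\}$. This stage has type $(4C_0,4C_0n_1)$.

Let $k\ge2$, and suppose that \eqref{eq:induction} holds for $k-1$. Apply
Lemma~\ref{lem:block} with parameters determined by
\[
m_k=\bigl\lceil\sqrt{L_k}\,\bigr\rceil,
\qquad
q_k=\Bigl\lfloor\frac{n_k}{m_k+\frac12}\Bigr\rfloor,
\qquad
(2\pi w_k)^{2m_k}=\frac{1}{n_k^{\alpha_k}L_k}.
\]
Since $n_k$ is large,
\[
\exp\bigl(-\sqrt{L_k}\,\bigr)\le w_k\le\tfrac14,
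\qquad
D_{k-1}\le n_k^{0.55}\le n_k^{0.9}\le q_k\le n_k,
\]
and $(m_k+\frac14)q_k\le n_k\le(m_k+\frac34)q_k$. For a suitable absolute $A$,
\[
M_k
=M_{k-1}\,n_k^{\alpha_k}\cdot C_0^{m_k+1}(2\pi)^{2m_k}w_k^{-1}L_k
\le n_k^{2\alpha_k}\exp\bigl(A\sqrt{L_k}\,\bigr)
\le n_{k+1}^{\alpha_{k+1}}.
\]
The last inequality is where we use $n_{k+1}\ge n_k^2$. The other two conditions in
\eqref{eq:induction} are immediate from the bounds for $m_k$, $q_k$, and $w_k$.

It remains to check the hypotheses of Proposition~\ref{prop:limit}. We have
$M_k\le n_k^{0.05}\le n_{k-1}^{0.2}$, and so
\[
\tau_k\le C_1n_k^2\exp\bigl(-\tfrac14n_k^{0.175}\bigr)\le\frac1{n_k}.
\]
The arcs of $\mathcal I_{k-1}$ are disjoint, so the sum of their squared lengths is at most
$n_{k-1}^{-0.9}$. Lemma~\ref{lem:block}(c) therefore gives
\[
\norm{\fhat{f_k}-\fhat{f_{k-1}}}_\infty
\le\frac1{n_k}+Cn_{k-1}^{-0.25}\sqrt{L_k},
\]
which is summable. Finally, $n_k\le q_j/2$ for $j>k$, and
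$M_{k-1}(2\pi w_k)^{2m_k}\le1/L_k$. The proposition applies with $\mathcal K$ equal to the
set of all $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)}]
Suppose that some pseudofunction is null along $(n_k)$. By Lemma~\ref{lem:normalize} we
may take it to be normalized. Necessarily $\lambda>1$; fix $\kappa$ with
$\lambda<\kappa<2$. Let $n$ be a sufficiently large term of the sequence, and write
$E(n)=n^\beta$, where $\beta>0$. Since the energy tends to infinity,
Proposition~\ref{prop:squaring} provides $s\ge n$ such that
\[
E(s)\ge3\,\frac sn\,n^{\kappa\beta}.
\]
In particular $s>n$. Comparison with $E(s)\le3s$ shows that $\kappa\beta\le1$, and
consequently $E(s)\ge s^{\kappa\beta}$.

Let $n'$ be the first term of the sequence with $n'\ge s$. Then $n'\le s^\lambda$. Writing
$E(n')=(n')^{\beta'}$, we obtain
\[
\beta'\ge\frac\kappa\lambda\,\beta.
\]
We may now repeat the argument with $n'$ in place of $n$. The resulting exponents grow
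geometrically, although each of them is at most $1/\kappa$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lambda}]
If $\lambda\ge2$, then $n_k^2$ is an integer not exceeding $\exp(\lambda^{k+1})$, and hence
$n_k^2\le n_{k+1}$. If $\lambda<\lambda'<2$, then $n_{k+1}\le n_k^{\lambda'}$ for all large
$k$. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Long gaps and Bary's conjecture}\label{sec:gaps}

Throughout this section $(n_k)$ satisfies \eqref{eq:long-gaps}. Put
\[
\Lambda=\bigl\{\pm(n_k+\tfrac12):k\ge1\bigr\},
\qquad
d(t)=\dist(t,\Lambda).
\]
The integral of $d$ between $n_k+\frac12$ and $n_{k+1}+\frac12$ is $(n_{k+1}-n_k)^2/4$.
Hence
\begin{equation}\label{eq:d-integral}
\int_1^\infty\frac{d(t)}{t^2}\,dt=\infty.
\end{equation}

\subsection{A quasianalyticity lemma}

We need the Carleman--Tsuji form of the Phragm\'en--Lindel\"of principle
\cite[Theorem~III.68]{Tsuji}.

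\begin{theorem}[Carleman--Tsuji]\label{thm:tsuji}
Let $\Omega$ be an unbounded domain contained in the lower half-plane, and let
$\vartheta(t)$ be the angular measure of $\Omega\cap\{\abs z=t\}$. Suppose that $H$ is
entire, that $\abs H\le1$ on $\partial\Omega$, and that $\abs H>1$ somewhere in $\Omega$.
Then there are $c,R_0>0$ such that, for all large $R$,
\[
\sup_{z\in\Omega,\ \abs z=2R}\log\abs{H(z)}
\ge c\exp\left(\pi\int_{R_0}^R\frac{dt}{t\,\vartheta(t)}\right).
\]
\end{theorem}

Beurling's gap theorem concerns exponential sums with constant coefficients. The next
lemma is a local version in which the coefficients are analytic functions.

\begin{lemma}\label{lem:quasi}
Let $0<\rho<\delta$. For $\nu\in\Lambda$, let $G_\nu$ be holomorphic in the strip
$\abs{\re y}<\delta$, and assume that
\[
\sum_{\nu\in\Lambda}\ \sup_{\abs{\re y}\le\delta'}\abs{G_\nu(y)}\,e^{\pi\abs{\im y}}<\infty
\qquad\text{for every }\delta'<\delta.
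\]
If the function
\[
\Phi(y)=\sum_{\nu\in\Lambda}G_\nu(y)\,e(\nu y),
\qquad -\delta<y<\delta,
\]
vanishes on $(-\rho,\rho)$, then it vanishes on $(-\delta,\delta)$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider positive $y$. Suppose that $\Phi=0$ on $[0,a]$, where
$0<a<\delta$, and choose $0<r\le a$ with $a+r<\delta$. We show that $\Phi$ vanishes on
$[a,a+r/(2\pi)]$. Since $\Phi$ is continuous, this will prove the lemma. In this proof
$C$ may depend on $a$, $r$, and the functions $G_\nu$.

For $b\in\{a-r,a,a+r\}$ and complex $z$ with $\re z\notin\Lambda$, define
\[
B_b(z)=e(az)\sum_{\nu\in\Lambda}\int_b^{b\pm i\infty}G_\nu(y)\,e\bigl((\nu-z)y\bigr)\,dy.
\]
The integral is taken along the upward vertical ray if $\nu>\re z$, and along the downward
one if $\nu<\re z$. On either ray, $\abs{e((\nu-z)y)}\le\exp(2\pi b\im z)$. Thus $B_b$ is
holomorphic in each vertical strip between consecutive points of $\Lambda$, and
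\begin{equation}\label{eq:B-bound}
\abs{B_b(z)}\le C\exp\bigl(2\pi(b-a)\im z\bigr).
\end{equation}
By Cauchy's theorem,
\[
B_b(z)-B_{b'}(z)=\int_b^{b'}\Phi(y)\,e\bigl(-z(y-a)\bigr)\,dy.
\]
It follows that $B_a=B_{a-r}$, and that
\[
F(z):=\int_0^r\Phi(a+y)\,e(-zy)\,dy=B_a(z)-B_{a+r}(z).
\]
Applying \eqref{eq:B-bound} with $b=a$ and with $b=a-r$, we find that
\[
\abs{B_a(z)}\le C\exp\bigl(-2\pi r\max\{\im z,0\}\bigr).
\]

Let $t\in\R\setminus\Lambda$ and $z=t-id(t)/2$. The function $B_a$ is holomorphic in the
open disc with center $t$ and radius $d(t)$. The Poisson kernel of this disc at $z$ is at
least $1/3$, and the mean of $\max\{\im\zeta,0\}$ over the boundary circle is $d(t)/\pi$.
Since $\log\abs{B_a}$ is subharmonic,
\[
\abs{B_a(z)}\le C\exp\bigl(-\tfrac23rd(t)\bigr).
\]
Moreover, $\abs{B_{a+r}(z)}\le C\exp(-\pi rd(t))$ by \eqref{eq:B-bound}. As $F$ is bounded
on $\R$, we conclude that the entire function $H(z)=F(z)e^{irz}$ is bounded on the
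boundary of
\[
\Omega=\bigl\{z:\im z<-\tfrac12d(\re z)\bigr\}.
\]

For large $t$, the disc with center $t$ and radius $d(t)/4$ does not meet $\Omega$. Hence
$\vartheta(t)\le\pi-d(t)/(4t)$, and
\[
\frac{\pi}{t\,\vartheta(t)}\ge\frac1t+\frac{d(t)}{4\pi t^2}.
\]
If $H$ were unbounded in $\Omega$, then Theorem~\ref{thm:tsuji} and \eqref{eq:d-integral}
would force $\max_{\abs z=2R}\log\abs{H(z)}$ to grow faster than $R$. This is impossible,
because $H$ has exponential type. Therefore $H$ is bounded on the negative imaginary
axis. It is also bounded on $\R$, so the Phragm\'en--Lindel\"of principle for quadrants
gives
\[
\abs{F(z)}\le Ce^{-r\abs{\im z}}
\qquad\text{whenever }\im z\le0.
\]
By the Paley--Wiener theorem, $\Phi(a+y)=0$ for $0\le y\le r/(2\pi)$.
\end{proof}

\subsection{Shrinking the support to a point}

For $0<\delta<\frac12$, put $\Gamma_\delta=\{x\in\T:\tnorm x\ge\delta\}$, and regard
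$C_c^\infty((-\delta,\delta))$ as a subspace of $C^\infty(\T)$.

\begin{proposition}\label{prop:shrink}
Let $0<\rho<\delta<\frac12$ and $\eps>0$. For every real odd
$f\in C_c^\infty((-\delta,\delta))$ there is a real odd $g\in C_c^\infty((-\rho,\rho))$
such that
\[
\sup_k\ \sup_{x\in\Gamma_\delta}\abs{S_{n_k}(g-f)(x)}<\eps.
\]
\end{proposition}

\begin{proof}
Let $X$ be the Banach space of sequences in $C(\Gamma_\delta)$ which tend to zero
uniformly. The map $Ru=(S_{n_k}u|_{\Gamma_\delta})_k$ sends $C_c^\infty((-\delta,\delta))$
into $X$. A bounded linear functional $\ell$ on $X$ is given by complex measures $\mu_k$
on $\Gamma_\delta$ with $\sum_k\norm{\mu_k}<\infty$. Using the Dirichlet kernel, we can
write
\[
\ell(Ru)=\int_{-\delta}^{\delta}u\,\Phi,
\qquad
\Phi(y)=\sum_k\int_{[\delta,1-\delta]}
\frac{\sin\bigl(2\pi(n_k+\frac12)(x-y)\bigr)}{\sin\pi(x-y)}\,d\mu_k(x).
\]
For $x\in[\delta,1-\delta]$ and $\abs{\re y}\le\delta'<\delta$, we have
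$\abs{\sin\pi(x-y)}\ge c\,e^{\pi\abs{\im y}}$, with $c$ depending on $\delta-\delta'$.
Expanding the numerator into two exponentials therefore puts $\Phi$ in the form required
by Lemma~\ref{lem:quasi}.

If $\ell(Ru)=0$ for every $u\in C_c^\infty((-\rho,\rho))$, then $\Phi$ vanishes on
$(-\rho,\rho)$. The lemma then gives $\ell(Rf)=0$. By the Hahn--Banach theorem, there is
$g\in C_c^\infty((-\rho,\rho))$ with $\norm{Rg-Rf}_X<\eps$. Replacing $g$ by the odd part
of its real part does not increase this distance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}]
Put $\delta_j=2^{-j-1}$. Choose a real odd $f_1\in C_c^\infty((-\delta_1,\delta_1))$ with
$\fhat{f_1}(1)\ne0$. After multiplication by a constant, we may assume that the maximum
of $\abs{S_{n_1}f_1}$ on $\Gamma_{\delta_1}$ is $2$. Proposition~\ref{prop:shrink} gives,
inductively, real odd functions $f_j\in C_c^\infty((-\delta_j,\delta_j))$ such that
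\begin{equation}\label{eq:cauchy}
\sup_k\ \sup_{x\in\Gamma_{\delta_j}}\abs{S_{n_k}(f_{j+1}-f_j)(x)}<2^{-j}.
\end{equation}
For fixed $k$, the polynomials $S_{n_k}f_j$ converge uniformly on $\Gamma_{\delta_1}$.
They have bounded degree, so their coefficients converge. Let
\[
\fhat T(l)=\lim_{j\to\infty}\fhat{f_j}(l).
\]
Then $T$ is a real sine series. It is nonzero, since
$\abs{S_{n_1}T-S_{n_1}f_1}\le1$ on $\Gamma_{\delta_1}$.

Every partial sum of $T$ vanishes at $0$. If $x\ne0$, then $x\in\Gamma_{\delta_j}$ for all
large $j$. For such $j$, the sums $S_{n_k}f_j(x)$ tend to $f_j(x)=0$, and
\eqref{eq:cauchy} yields
\[
\limsup_{k\to\infty}\abs{S_{n_k}T(x)}\le2^{1-j}.
\]
Letting $j$ tend to infinity completes the proof.
\end{proof}

\section{Box size and thin supports}\label{sec:size}

\subsection{Box and packing dimensions}\label{subsec:dimensions}

For a nonempty compact set $K\subseteq\T$, let $N(K,\delta)$ be the smallest number of
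closed arcs of length $\delta$ that cover $K$. We use the formulas
\[
\dimB K=\limsup_{\delta\searrow0}\frac{\log N(K,\delta)}{\log(1/\delta)},
\qquad
\dimP K=\inf\Bigl\{\sup_j\dimB F_j:K\subseteq\bigcup_jF_j\Bigr\},
\]
where the infimum runs over countable covers by compact sets; see
\cite[Chapter~3]{Falconer}. In particular, $\dimP K\le\dimB K$.

\subsection{Lower bounds forced by small partial sums}

We prove the lower bound at each of the scales $1/n_k$.

\begin{proposition}\label{prop:lower}
If $T$ is a normalized pseudofunction that is null along $(n_k)$, and $K=\supp T$, then
\[
\liminf_{k\to\infty}\frac{\log N(K,1/n_k)}{\log n_k}\ge\frac23.
\]
\end{proposition}

\begin{proof}
Let $n=n_k$ be large, and put $P=S_nT$ and $\mathcal N=N(K,1/n)$. For small $r>0$, let
$\psi_r$ be the convolution of $\phi_r$ with the indicator of the $2r$-neighborhood of
$K$. Then $0\le\psi_r\le1$, the function $\psi_r$ equals $1$ near $K$, it is supported
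within distance $3r$ of $K$, and
\[
\abs{\psi_r'}\le\frac Cr,
\qquad
\lvert\fhat{\psi_r}(l)\rvert\le\lvert\fhat\phi(rl)\rvert.
\]

We first bound the energy from above. Take $\psi=\psi_{1/(3n)}$ and $G=\psi\,\chi(P)$. The
support of $\psi$ is covered by $\mathcal N$ arcs of length $3/n$. Let $J$ be one of them,
and let $Q$ be the Taylor polynomial of $P$ at the center of $J$, of degree
$m=\lceil\log n\rceil$. Since $\norm{P^{(j)}}_\infty\le3n(2\pi n)^j$, Taylor's theorem
shows that $\abs{P-Q}\le1$ and $\abs{P'-Q'}\le1$ on $J$ when $n$ is large. The polynomial
$Q$ is constant or takes each value at most $m$ times. Hence
\[
\int_{J\cap\{\abs P\le3\}}\abs{P'}
\le1+\int_{J\cap\{\abs Q\le4\}}\abs{Q'}
\le1+8m.
\]
It follows that $\norm{G'}_1\le C\mathcal N\log n$. We also have $\norm{G'}_2\le Cn^2$.
Lemma~\ref{lem:truncation} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:energy-upper}
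E(n)\le\norm G_A
\le C+C\sum_{j\ge0}\min\bigl\{\sqrt{\mathcal N\log n},\ 2^{-j/2}n^2\bigr\}
\le C\sqrt{\mathcal N}\,(\log n)^{3/2}.
\end{equation}

For the opposite estimate, fix $l_0$ with $\fhat T(l_0)\ne0$, fix $0<\eps<1$, and take
$r=n^{\eps-1}$. Since $\psi_rT=T$,
\[
\lvert\fhat T(l_0)\rvert
\le\sqrt{E(n)}\,\norm{\psi_r}_2+\sum_{\abs l>n}\lvert\fhat\phi(r(l_0-l))\rvert.
\]
The last sum tends to zero, because $rn=n^\eps$ and $\fhat\phi$ decays rapidly. Moreover,
$\norm{\psi_r}_2^2\le7\mathcal Nr$. Thus $\mathcal NE(n)\ge cn^{1-\eps}$ for large $n$,
with $c$ depending on $T$. Together with \eqref{eq:energy-upper}, this gives
\[
(\mathcal N\log n)^{3/2}\ge cn^{1-\eps}.
\]
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:packing}
If a pseudofunction $T$ is null along some sequence, then $\dimP(\supp T)\ge2/3$.
\end{corollary}

\begin{proof}
Cover $K=\supp T$ by countably many compact sets $F_j$. By Baire's theorem, some $F_j$
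contains a nonempty set of the form $K\cap U$, where $U$ is an open arc.
Lemma~\ref{lem:normalize} and Proposition~\ref{prop:lower} show that $\dimB F_j\ge2/3$.
\end{proof}

\subsection{Thin supports at the critical dimension}

We use Lemma~\ref{lem:block} in two ways. At most steps we take $m=0$, which only thins
the support. At a sparse set of steps we take $m>0$ in order to produce a small partial
sum. Such a step is very costly in total mass, and the steps that follow it allow the
construction to recover.

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
In view of Corollary~\ref{cor:packing}, it remains to construct an example whose support
has upper box dimension at most $2/3$. We do so in three steps. The constants implicit in
the notation $O(\cdot)$ are absolute.

\smallskip
\noindent\emph{Step 1: the geometry.}
Let $k_0$ be a large integer. Define
\[
\ell_k=2^{-3k^2},
\qquad
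t_k=\lfloor\sqrt k\rfloor,
\qquad
w_k=2^{-2k+t_k},
\qquad
q_k=\frac{2w_k}{\ell_k}.
\]
Then $q_k$ is an even integer and $q_k\ell_{k-1}=2^{4k-2+t_k}$. Put $P_{k_0}=2^{2k_0^2}$
and $P_k=3q_k\ell_{k-1}P_{k-1}$ for $k>k_0$, so that
\begin{equation}\label{eq:count}
P_k=3^{k-k_0}\,2^{2k^2+s_k},
\qquad\text{where }s_k=\sum_{k_0<i\le k}t_i.
\end{equation}

For the initial stage, take $w=P_{k_0}\ell_{k_0}/2$ and $f_{k_0}(x)=h_{0,w}(P_{k_0}x)$, and
let $\mathcal I_{k_0}$ consist of the components of $\{\tnorm{P_{k_0}x}\le w\}$. This
stage has type
\[
(M_{k_0},D_{k_0})=\bigl(C_0/w,\ 2C_0/\ell_{k_0}\bigr).
\]
We obtain the $k$th stage by Lemma~\ref{lem:block}, with $q_k$ and $w_k$ as above and with
$m_k$ to be chosen. By part (a) of that lemma, $\mathcal I_k$ consists of at most $P_k$
arcs, each of length at most $\ell_k$.

\smallskip
\noindent\emph{Step 2: the choice of the weights.}
Put $V_k=M_kP_k\ell_k$, which is an upper bound for $\norm{f_k}_1$. We have
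$V_{k_0}=2C_0$. Since $P_k\ell_k=6w_kP_{k-1}\ell_{k-1}$,
\begin{equation}\label{eq:V-recursion}
V_k=6C_0^{m_k+1}w_k^{-2m_k}V_{k-1}.
\end{equation}
Call an index $k>k_0$ \emph{special} if $V_{k-1}\le(12C_0)^k$. For special $k$, let $m_k$
be the least nonnegative integer such that
\begin{equation}\label{eq:special}
M_{k-1}(2\pi w_k)^{2m_k}\le\frac1k.
\end{equation}
For every other $k$, put $m_k=0$. The index $k_0+1$ is special. A step which is not
special multiplies $V_{k-1}$ by only $6C_0$, so the set $\mathcal K$ of special indices is
infinite.

Let $k$ be special. By \eqref{eq:count}, $P_{k-1}\ell_{k-1}\ge2^{-k^2}$, and hence
$M_{k-1}\le2^{k^2+O(k)}$. Since $(2\pi w_k)^{2k}=2^{-4k^2+O(k^{3/2})}$, we have
$1\le m_k\le k$ when $k_0$ is large. The minimality of $m_k$ gives
\[
w_k^{-2m_k}\le k\,(2\pi)^{2m_k}w_k^{-2}M_{k-1}\le2^{k^2+O(k)}.
\]
By \eqref{eq:V-recursion}, it follows that
\begin{equation}\label{eq:V-bound}
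V_k\le2^{k^2+O(k)}.
\end{equation}
Applying \eqref{eq:V-recursion} from the last special index onward, we see that
\eqref{eq:V-bound} holds for every $k>k_0$. In particular, $M_k\le2^{2k^2+O(k)}$.

Since $m_k\le k$ and $D_k=D_{k-1}+2C_0(m_k+1)/\ell_k$, induction gives
\[
D_k\le\frac{4C_0(k+1)}{\ell_k}.
\]
Thus $q_k/D_{k-1}\ge4^k$ when $k_0$ is large. This justifies each application of
Lemma~\ref{lem:block}, and it shows that
\[
\tau_k\le2^{O(k^2)}\exp(-2^{k-2})\le2^{-k}.
\]

\smallskip
\noindent\emph{Step 3: convergence and dimension.}
We have $w_kM_k\ell_{k-1}P_{k-1}=V_k/6$ and $\log D_k=O(k^2)$. By
Lemma~\ref{lem:block}(c), \eqref{eq:count}, and \eqref{eq:V-bound},
\[
\norm{\fhat{f_k}-\fhat{f_{k-1}}}_\infty
\le\tau_k+\frac{Ck\,V_k}{\sqrt{P_{k-1}}}
\le2^{-k}+2^{-s_{k-1}/2+O(k)}.
\]
This is summable, because $s_k\sim\frac23k^{3/2}$. Put $n_k=(m_k+\frac12)q_k$. Since
$q_{k+1}\ge2^{6k}q_k$, the sequence $(n_k)$ is increasing, and $n_k\le q_j/2$ for all
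$j>k$. By \eqref{eq:special} and Proposition~\ref{prop:limit}, there is a pseudofunction
$T$ which is null along $(n_k)_{k\in\mathcal K}$ and whose support $K$ is covered by every
$\mathcal I_k$.

If $\ell_k\le\delta<\ell_{k-1}$, then $N(K,\delta)\le P_k$, and so
\[
\frac{\log N(K,\delta)}{\log(1/\delta)}
\le\frac{2k^2+O(k^{3/2})}{3(k-1)^2}
\xrightarrow[k\to\infty]{}\frac23.
\]
Therefore $\dimB K\le2/3$, and Corollary~\ref{cor:packing} gives
$\dimB K=\dimP K=2/3$.
\end{proof}

\end{document}
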